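\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{THEO}{Theorem}
\renewcommand{\theTHEO}{\Alph{THEO}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bCP}{\mathbb{CP}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tp}{^{\mathsf T}}
\numberwithin{equation}{section}

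\begin{document}

\title[Permanental roots of random matrices]
{Permanental roots of random matrices:\\ a proof of Fyodorov's conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \emph{permanental roots} of an $n\times n$ matrix $X$ are the zeros of
$\per(zI+X)$. In 2006 Fyodorov conjectured their limiting distribution for the
Gaussian ensembles and for the circular unitary ensemble. We prove these
conjectures.

For complex Ginibre matrices the roots obey the circular law, on every scale
larger than $\sqrt{\log n/n}$. For Haar unitary matrices they become uniform on
a hemisphere of $\bCP^1$, and for truncations of Haar unitary matrices on a
smaller spherical cap. In particular the permanent of a Haar unitary matrix has
modulus $2^{-n+o(n)}$ in probability. For Wigner matrices the roots follow the
semicircle law on the imaginary axis.

The proof adapts Shapiro's potential-theoretic treatment of level crossings in
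random pencils. It reduces the problem to an upper bound on the mean number of
roots in a disc. We obtain this bound, with the sharp constant, from two
inequalities for a pair of columns.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem}
Omitting the signs in the expansion of the characteristic polynomial gives the
\emph{permanental polynomial}
\[
 p_X(z):=\per(zI+X)=\sum_{\pi\in S_n}\prod_{i=1}^n(zI+X)_{i\pi(i)} .
\]
It is monic of degree $n$. We call its zeros $\lambda_1,\dots,\lambda_n$ the
\emph{permanental roots} of $X$ and put $\mu_X:=\frac1n\sum_j\delta_{\lambda_j}$.
(The more common convention $\per(zI-X)$ leads to the same statements, since all
our classes of ensembles are stable under $X\mapsto-X$.)

Fyodorov \cite{Fy} computed correlation functions of $p_X$ for the classical
ensembles and, on this basis, predicted the limits of $\mu_X$. A \emph{Ginibre
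matrix} below has independent centered complex Gaussian entries of variance $1/n$,
and the GUE and GOE are scaled so that their spectra fill $[-2,2]$.

\begin{conjecture}[\cite{Fy}]\label{conj}
As $n\to\infty$, the permanental roots are distributed
\begin{enumerate}
\item[(i)] uniformly in the unit disc, for Ginibre matrices;
\item[(ii)] with density $\frac2\pi(1+|z|^2)^{-2}$ in the unit disc, for Haar
unitary matrices (CUE);
\item[(iii)] by the semicircle law on $[-2i,2i]$, for the GUE and the GOE.
\end{enumerate}
\end{conjecture}

The usual tools for eigenvalues do not apply here. The permanent is not invariant
under conjugation and is not a product of singular values, and no joint density of
the roots is known. Parts (i) and (ii) amount to a lower bound on $|\per(zI+X)|$
which is accurate up to a factor $e^{o(n)}$ throughout the disc.

Lower bounds for random permanents have been studied mostly without the shift $zI$.
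Tao and Vu \cite{TV} found the size of a Bernoulli permanent up to a factor
$n^{o(n)}$. Aaronson and Arkhipov \cite{AA} conjectured polynomial
anticoncentration for Gaussian permanents, and this was recently proved by Koehler
and Leung \cite{KL2}; their theorem concerns the single point $z=0$ in case (i).
Zeros of the permanent along a different pencil, in which $I$ is replaced by the
all-ones matrix, were studied in \cite{EM,KL1} for algorithmic purposes. We know of
no earlier proof of Conjecture~\ref{conj}.

\subsection{The mechanism}
We follow the strategy by which Shapiro \cite{Sh} found the distribution of the
level crossings of a random pencil $A+\lambda B$, another point process without a
usable joint density. He views the crossings as the divisor of a binary form on the
pencil, so that their potential is the normalized logarithm of this form. Everything
then depends on one scalar function, the mean of that logarithm. Under axial
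symmetry its derivative gives the mean mass of a spherical cap (the \emph{master
formula}). An upper bound for the logarithm is easy, and as soon as the mean attains
this bound, convergence in $L^1$ follows. Finally, the mean is controlled by an upper
bound for a one-point density (the \emph{Christoffel bound}).

Our form is $\per(\alpha I+\beta X)$ in place of the discriminant. For Ginibre and
unitary matrices the \emph{mean profile}
\[
 f(\zeta):=\bE\log|p_X(z)|^2,\qquad \zeta=|z|^2,
\]
depends on $\zeta$ alone, and the master formula reads
\[
 \zeta f'(\zeta)=\bE\,\#\{j:|\lambda_j|^2\le\zeta\}.
\]
The second moment of $p_X$ bounds $f$ from above. Since $p_X$ is monic,
$f(\zeta)\ge n\log\zeta$, and the two bounds meet outside the conjectured support.
Integrating the master formula inwards, we see that it suffices to prove that
\emph{no disc centered at the origin contains, on average, more roots than the
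conjecture allows}.

\subsection{The key computation}
In \cite{Sh} the density bound comes from a determinantal structure, which
permanental roots do not have. The following statement takes its place.

\begin{THEO}\label{th:key}
Let $G$ be an $n\times n$ Ginibre matrix, $n\ge2$, and let $E=\diag(1,\dots,1,0)$.
For every $r>0$, the expected number of zeros of $z\mapsto\per(zE+G)$ in the disc
$|z|\le r$ is at most $nr^2$.
\end{THEO}

The last column is left unshifted so that it can serve as a probe. The permanent is
a \emph{symmetric} bilinear form in this column and any other one. We use this
symmetry to bound the contribution of the $j$th diagonal entry to the number of
zeros by $nr^2\,\bE(|C_j|^2/\|C\|^2)$, where $C$ is the vector of cofactors of the
last column. These ratios add up to at most one.

Integrating out two Gaussian columns against each other is an idea of Koehler and
Leung \cite{KL2}, and our Lemma~\ref{lem:gauss} is an infinitesimal version of their
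comparison argument. We use none of their results. The new steps are the
application to a shifted matrix through the probe column, and a second inequality
(Lemma~\ref{lem:sphere}) which accounts exactly for the orthogonality of the columns
of a unitary matrix.

\subsection{Main results}
For a compactly supported probability measure $\nu$ write
\[
 V^\nu(z):=\int\log|z-w|^2\,d\nu(w).
\]
The letter $K$ denotes absolute constants, which may change from line to line.

\smallskip\noindent
\textbf{(1) The circular law.}
Let $\nu_\circ$ be the uniform measure on the unit disc. Its potential is $\zeta-1$
for $\zeta=|z|^2\le1$ and $\log\zeta$ otherwise.

\begin{THEO}\label{th:gin}
Let $G$ be an $n\times n$ Ginibre matrix, $n\ge2$. For every $z\in\bC$ and every
$\varphi\in C_c^2(\bC)$,
\begin{gather*}
 \bE\bigl|\log|p_G(z)|^2-nV^{\nu_\circ}(z)\bigr|\le2\log n+4,\\
 \bE\Bigl|\sum_j\varphi(\lambda_j)-n\int\varphi\,d\nu_\circ\Bigr|
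 \le\frac{\log n+2}{2\pi}\,\|\Delta\varphi\|_{L^1}.
\end{gather*}
In particular $\mu_G\to\nu_\circ$ weakly in probability.
\end{THEO}

The norm $\|\Delta\varphi\|_{L^1}$ is invariant under translations and dilations.
The circular law therefore holds locally, on all scales $r\gg\sqrt{\log n/n}$.

\smallskip\noindent
\textbf{(2) The uniform law on a spherical cap.}
Let $d\sigma=\pi^{-1}(1+|z|^2)^{-2}dx\,dy$ be the Fubini--Study measure. For
$\theta\ge1$ let $\nu_\theta$ be the restriction of $(\theta+1)\sigma$ to the cap
$|z|^2\le1/\theta$. This is a probability measure, with potential
\begin{equation}\label{eq:Vtheta}
 V^{\nu_\theta}(z)=
 \begin{cases}
 -\log\theta-(\theta+1)\log\dfrac{1+1/\theta}{1+\zeta},&\zeta\le1/\theta,\\[2mm]
 \log\zeta,&\zeta\ge1/\theta.
 \end{cases}
\end{equation}

\begin{THEO}\label{th:cue}
Let $5\le n\le N$, and let $X$ be the upper left $n\times n$ corner of a Haar
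unitary matrix of size $N$. For every $z\in\bC$,
\[
 \bE\bigl|\log|p_X(z)|^2-nV^{\nu_{N/n}}(z)\bigr|\le Kn^{2/3}\log N .
\]
If $n\to\infty$ and $N/n\to\theta\in[1,\infty)$, then $\mu_X\to\nu_\theta$ weakly in
probability.
\end{THEO}

The case $N=n$ is Conjecture~\ref{conj}(ii). Taking $z=0$ gives the typical size of
a boson sampling amplitude when the number of modes is proportional to the number of
photons.

\begin{corollary}
If $N/n\to\theta\in[1,\infty)$, then
$\frac1n\log|\per X|^2\to\theta\log\theta-(\theta+1)\log(\theta+1)$ in $L^1$. For a
Haar unitary $n\times n$ matrix $U$, $\frac1n\log|\per U|\to-\log2$ in $L^1$.
\end{corollary}

\smallskip\noindent
\textbf{(3) The semicircle law.}
The Hermitian case is easier, because the limit has no two-dimensional part. It
needs no Gaussian assumption.

\begin{THEO}\label{th:wig}
Let $H$ be a Hermitian $n\times n$ matrix whose entries on and above the diagonal are
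independent and centered. Assume that $\bE|H_{ij}|^2=1/n$ for $i\ne j$, and that
$\bE|H_{ij}|^4\le Q/n^2$ for all $i,j$, with $Q$ independent of $n$. Then $\mu_H$
converges weakly in probability to the semicircle law on $[-2i,2i]$.
\end{THEO}

\subsection{Organization}
In \S\ref{sec:pot} we set up the mean profile and the convergence criterion, and in
\S\ref{sec:upper} we bound the second moments. The inequalities for a pair of columns
are proved in \S\ref{sec:pair}. The Ginibre, unitary and Hermitian cases occupy
\S\ref{sec:gin}, \S\ref{sec:cue} and \S\ref{sec:wig}. Some remaining questions are
collected in \S\ref{sec:open}.

\section{The permanental form and its potential}\label{sec:pot}

\subsection{The mean profile}
Let $X$ be a Ginibre matrix or an $n\times n$ corner of a Haar unitary matrix. We
allow a different shift in each column and put
\[
 F(\zeta_1,\dots,\zeta_n):=\bE\log\bigl|\per\bigl(X+\diag(z_1,\dots,z_n)\bigr)\bigr|^2,
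 \qquad \zeta_j=|z_j|^2 .
\]
The right side depends only on the $\zeta_j$, because the law of $X$ is unchanged when
its columns are multiplied by phases. It is finite. Indeed, the permanent is a
polynomial which does not vanish identically on diagonal unitary matrices, and the
logarithm of such a polynomial is integrable for Gaussian and Haar measures.

\begin{lemma}\label{lem:profile}
The function $F$ is jointly convex in $(\log\zeta_1,\dots,\log\zeta_n)$. Let $P$ be the
permanent above with $z_j$ replaced by $0$, and let $C_j$ be the permanent with row
and column $j$ deleted. Then
\begin{equation}\label{eq:max}
 F=\bE\log\max\bigl(|P|^2,\zeta_j|C_j|^2\bigr).
\end{equation}
In particular $F$ is nondecreasing and $1$-Lipschitz in each $\log\zeta_j$, and
continuous at $\zeta_j=0$.
\end{lemma}

\begin{proof}
We may average over the arguments of the $z_j$. The torus mean of a plurisubharmonic
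function is convex in the logarithms of the radii. The permanent equals $P+z_jC_j$, so
\eqref{eq:max} is Jensen's formula.
\end{proof}

Put $f(\zeta):=F(\zeta,\dots,\zeta)$ and $f^0(\zeta):=F(\zeta,\dots,\zeta,0)$. Repeated
use of \eqref{eq:max} gives
\begin{equation}\label{eq:trivial}
 f\ge f^0,\qquad f(\zeta)\ge n\log\zeta,\qquad
 f^0(\zeta)\ge(n-1)\log\zeta+\bE\log|X_{nn}|^2 .
\end{equation}
Jensen's formula in the single variable $z$ gives the master formula of
\cite[\S2]{Sh} in the form we need:
\begin{equation}\label{eq:master}
 \bE\,\#\bigl\{z:\ |z|^2\le\zeta,\ \per(zE+X)=0\bigr\}
 =\frac{d^+f^0}{d\log\zeta}.
\end{equation}
Here $d^+$ is the right derivative and zeros are counted with multiplicity.

\subsection{Cofactors}
Let $M$ be an $m\times m$ matrix with columns $w_1,\dots,w_m$. Let $C\in\bC^m$ be the
vector of permanental cofactors of the last column, so that $\per M=C\tp w_m$. Fix
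$j<m$. For $i\ne l$ let $(B_0)_{il}$ be the permanent of $M$ with rows $i,l$ and columns
$j,m$ deleted, and put $(B_0)_{ii}=0$. The matrix $B_0$ is symmetric, it does not depend
on $w_j$ or $w_m$, and $C=B_0w_j$. If $w_j=x+z_je_j$, then, since $B_0$ is symmetric with
zero diagonal,
\begin{equation}\label{eq:cof}
 C=B_0x+z_jB_0e_j,\qquad C_j=(B_0e_j)\tp x .
\end{equation}
The occurrence of the same vector $B_0e_j$ in both formulas is what we shall exploit.

\subsection{The general criterion}
The next statement is a quantitative form of the passage from a one-sided bound and a
mean to $L^1$ convergence in \cite[\S5]{Sh}.

\begin{proposition}\label{prop:crit}
Let $p$ be a random monic polynomial with zeros $\lambda_1,\dots,\lambda_n$, and let
$\nu$ be a compactly supported probability measure with continuous potential. Suppose
that for all $z\in\bC$
\[
 \log\bE|p(z)|^2\le nV^\nu(z)+\alpha,\qquad \bE\log|p(z)|^2\ge nV^\nu(z)-\beta .
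\]
Put $\varepsilon=\beta+2\log(1+e^\alpha)$. Then
$\bE\bigl|\log|p(z)|^2-nV^\nu(z)\bigr|\le\varepsilon$ for all $z$, and
\[
 \bE\Bigl|\sum_j\varphi(\lambda_j)-n\int\varphi\,d\nu\Bigr|
 \le\frac{\varepsilon}{4\pi}\|\Delta\varphi\|_{L^1},\qquad\varphi\in C_c^2(\bC).
\]
\end{proposition}

\begin{proof}
Let $Y=\log|p|^2-nV^\nu$. We have $|Y|=2Y^+-Y$ and
$\bE Y^+\le\bE\log(1+e^Y)\le\log(1+e^\alpha)$, which proves the first claim. The
quantity inside the absolute value in the second claim is
$\frac1{4\pi}\int Y\Delta\varphi\,dx\,dy$.
\end{proof}

If $\varepsilon=o(n)$, the empirical measures converge vaguely in probability. They then
converge weakly, because the limit has mass one.

\section{The one-sided bound}\label{sec:upper}

For Ginibre and CUE matrices the second moments below were computed in \cite{Fy}.

\begin{lemma}\label{lem:second}
For all $z\in\bC$, in the settings of Theorems~\ref{th:gin} and~\ref{th:cue}
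respectively,
\[
 \bE|p_G(z)|^2\le e\sqrt n\;e^{nV^{\nu_\circ}(z)},\qquad
 \bE|p_X(z)|^2\le2(N+n+1)\,e^{nV^{\nu_{N/n}}(z)} .
\]
\end{lemma}

\begin{proof}
Expand $p_X(z)=\sum_Jz^{n-|J|}\per X_J$ over the principal submatrices. The terms are
orthogonal, by invariance under column phases. Let $|J|=k$. In the Ginibre case
$\bE|\per G_J|^2=k!/n^k$, so
\[
 \bE|p_G(z)|^2=\frac{n!}{n^n}\sum_{j=0}^n\frac{(n\zeta)^j}{j!}\le e\sqrt n\,e^{n(\zeta-1)} .
\]
In the unitary case $\per X_J$ is a diagonal matrix coefficient, at a unit vector, of the
irreducible representation $\operatorname{Sym}^k\bC^N$ of $U(N)$. Schur orthogonality gives
$\bE|\per X_J|^2=\binom{N+k-1}{k}^{-1}$, so
\[
 \bE|p_X(z)|^2=\binom{N+n-1}{n}^{-1}\sum_{j=0}^n\binom{N+n-1}{j}\zeta^j
 \le\frac{2(1+\zeta)^{N+n}}{\binom{N+n}{n}} .
\]
We also have $\binom{N+n}n\ge(N+n)^{N+n}/\bigl((N+n+1)N^Nn^n\bigr)$. This proves both
claims on the support of the limiting measure. They extend to larger $\zeta$, because
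$\zeta^{-n}\,\bE|p(z)|^2$ is nonincreasing.
\end{proof}

\section{Inequalities for a pair of columns}\label{sec:pair}

In this section $B$ is a complex symmetric $d\times d$ matrix and $a\in\bC^d$. We use
Takagi's factorization $B=W\Sigma W\tp$, where $W$ is unitary and
$\Sigma=\diag(\sigma_1,\dots,\sigma_d)\ge0$; see \cite[\S4.4]{HJ}.

\subsection{A Gaussian column}

\begin{lemma}\label{lem:gauss}
Let $(B,a)\ne(0,0)$, let $x$ be a standard complex Gaussian vector in $\bC^d$, and put
$L(\zeta)=\bE\log\|Bx+\sqrt\zeta\,a\|^2$. For $\zeta'\ge\zeta>0$,
\[
 L(\zeta')-L(\zeta)\le(\zeta'-\zeta)\;\bE\frac{|a\tp x|^2}{\|Bx+\sqrt\zeta\,a\|^2}.
\]
\end{lemma}

\begin{proof}
Replace $x$ by $W\tp x$ and $a$ by $W^*a$. This preserves $a\tp x$ and the law of $x$,
so we may assume that $B=\Sigma$. Write $R=\|Bx+\sqrt\zeta a\|^2$. For $t>0$ a Gaussian
integration gives
\[
 \phi_t(\zeta):=\bE e^{-tR}=e^{-t\zeta v_t}\prod_i\frac1{1+t\sigma_i^2},
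 \qquad v_t:=\sum_i\frac{|a_i|^2}{1+t\sigma_i^2}.
\]
By Frullani's formula for the logarithm and the inequality $1-e^{-s}\le s$,
\[
 L(\zeta')-L(\zeta)=\int_0^\infty\bigl(\phi_t(\zeta)-\phi_t(\zeta')\bigr)\frac{dt}t
 \le(\zeta'-\zeta)\int_0^\infty v_t\,\phi_t(\zeta)\,dt .
\]
Under the probability measure with density $e^{-tR}/\phi_t(\zeta)$, the $x_i$ are
independent complex Gaussians with some means and with variances $(1+t\sigma_i^2)^{-1}$.
The variance of $a\tp x$ under this measure is exactly $v_t$. Hence
$v_t\phi_t(\zeta)\le\bE\bigl[|a\tp x|^2e^{-tR}\bigr]$, and integration over $t$ completes
the proof.
\end{proof}

\subsection{A spherical column}
Let $\xi$ be uniform on the unit sphere of $\bC^d$. For $z\in\bC$ put
\begin{equation}\label{eq:bhS}
 b=B\xi+za,\qquad h=\xi\tp b,\qquad \eta=b-h\bar\xi,\qquad S=\|\eta\|^2=\|b\|^2-|h|^2 .
\end{equation}
Thus $S$ is the squared norm of the functional $v\mapsto b\tp v$ on the orthogonal
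complement of $\xi$. Multiplying $\xi$ by a phase shows that the law of $(|h|,S)$ depends
only on $\zeta=|z|^2$. Since $\eta$ is affine in $z$, the function $\bE\log S$ is convex
and nondecreasing in $\log\zeta$.

\begin{lemma}\label{lem:sphere}
Let $d\ge4$ and $z\ne0$, and assume $\bE\log S>-\infty$. Let $\mu$ be the left derivative
of $\bE\log S$ with respect to $\log\zeta$. Then
\[
 (d-2)\,\bE\frac{|h|^2}S\le2-\mu+\frac2{d-3}.
\]
\end{lemma}

\begin{proof}
We may absorb $z$ into $a$ and work at $z=1$. Note that $\xi\tp\eta=0$. Introduce the
vector field $D=\sum_i\eta_i\,\partial/\partial\bar\xi_i$ and its conjugate $\bar D$.

\smallskip\noindent\emph{Step 1: integration by parts.}
The fields $R_{ij}=\xi_j\,\partial/\partial\bar\xi_i-\xi_i\,\partial/\partial\bar\xi_j$
are complex linear combinations of infinitesimal rotations of the sphere. So
$\bE R_{ij}\Psi=0$ for every smooth $\Psi$. On the sphere
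$D=\sum_{i,j}b_i\bar\xi_jR_{ij}$, and $\sum_{i,j}R_{ij}(b_i\bar\xi_j)=-(d-1)h$. Therefore
\begin{equation}\label{eq:ibp}
 \bE D\Psi=(d-1)\,\bE[h\Psi],\qquad \bE\bar D\Psi=(d-1)\,\bE[\bar h\Psi].
\end{equation}

\smallskip\noindent\emph{Step 2: the derivatives.}
Put
\[
 w=\eta\tp\bar a,\qquad k=\eta\tp\bar B\eta,\qquad y=B\bar\eta-(\xi\tp B\bar\eta)\,\bar\xi .
\]
Then $k=\eta\tp\bar y$, so that $|k|^2\le S\|y\|^2$. Since $B$ is symmetric,
$\bar\xi\tp\bar B\eta=\eta\tp(\bar b-\bar a)=S-w$. We have $Db=0$, $Dh=0$,
$D\bar\xi=\eta$ and $D\bar b=\bar B\eta$. Hence
\[
 D\bar h=2S-w,\qquad DS=b\tp\bar B\eta-h(2S-w)=k-hS .
\]
Moreover $\bar D\eta=B\bar\eta-(2S-\bar w)\bar\xi=y-S\bar\xi$, which gives
\[
 \bar Dk=2(\bar B\eta)\tp\bar D\eta=2\|y\|^2-2S(S-w).
\]
Let $\chi=\chi(S)$ and $\psi=\psi(S)$ be smooth real functions. Apply the first identity
in \eqref{eq:ibp} to $\bar h\chi$ and the second to $k\psi$. We obtain
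\begin{align}
 \bE\bigl[|h|^2\bigl((d-1)\chi+S\chi'\bigr)\bigr]
 &=\bE[(2S-w)\chi]+\bE[\bar hk\chi'],\label{eq:id1}\\
 \bE\bigl[\bar hk\bigl((d-1)\psi+S\psi'\bigr)\bigr]
 &=\bE\bigl[2\|y\|^2\psi+|k|^2\psi'\bigr]-2\,\bE[S(S-w)\psi].\label{eq:id2}
\end{align}

\smallskip\noindent\emph{Step 3: the choice of $\chi$ and $\psi$.}
For $\delta>0$ put $T=S+\delta$ and
\[
 \psi=\frac1{T^2},\qquad\chi=\frac1T+\frac{\delta}{(d-3)T^2}.
\]
Direct calculation shows that
\[
 (d-1)\psi+S\psi'=-(d-3)\chi',\qquad (d-1)\chi+S\chi'\ge\frac{d-2}T,\qquad S\chi\le1 .
\]
The first expectation on the right of \eqref{eq:id2} is nonnegative, because
$|k|^2\le T\|y\|^2$. Substituting \eqref{eq:id2} into \eqref{eq:id1} and taking real
parts, we get
\begin{equation}\label{eq:reg}
 (d-2)\,\bE\frac{|h|^2}T\le2+\frac2{d-3}-\bE\frac{\re w}T
 -\frac1{d-3}\,\bE\Bigl[\Bigl(\frac1T+\frac S{T^2}\Bigr)\re w\Bigr].
\end{equation}

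\smallskip\noindent\emph{Step 4: the terms containing $w$.}
For real $z$ the derivative of $S$ with respect to $\log\zeta$ at $z=1$ is $\re w$. So
$\bE[g'(S)\re w]$ is the derivative of $\bE g(S)$ with respect to $\log\zeta$. Suppose
that $sg'(s)$ is nonnegative and nondecreasing. Then $g(S)$ is subharmonic in $z$, and
$\bE g(S)$ is convex and nondecreasing in $\log\zeta$.

This applies to $g'(S)=1/T+S/T^2$, so the last term of \eqref{eq:reg} may be dropped. It
also applies to $g(S)=\log T$. As $\delta\downarrow0$ the convex functions $\bE\log T$
decrease to $\bE\log S$, whence $\liminf\bE[\re w/T]\ge\mu$. Monotone convergence on the
left of \eqref{eq:reg} finishes the proof.
\end{proof}

\begin{remark}
For $B=I$ and $a=0$ the variable $|h|^2$ has the law $\mathrm{Beta}(1,\frac{d-1}2)$, and
Lemma~\ref{lem:sphere} is an equality. For $B=0$ the left side equals $1=2-\mu$. So
neither the constant $2$ nor the coefficient of $\mu$ can be improved.
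\end{remark}

\subsection{A crude bound from $U(2)$ symmetry}
Lemma~\ref{lem:sphere} is useful only when $d$ is large. In a full unitary matrix, two
columns are determined by the others up to the action of $U(2)$. This remaining symmetry
still gives a weak estimate.

\begin{lemma}\label{lem:U2}
Let $d=2$ and let $(x,y)$ be a Haar distributed orthonormal basis of $\bC^2$. For all
$t>0$,
\[
 \bP\bigl(|x\tp Bx+a\tp x|>t\,|y\tp Bx+a\tp y|\bigr)\le4t^{-1/2}.
\]
\end{lemma}

\begin{proof}
We may assume that $\max(\|B\|,\|a\|)=1$, so that $|x\tp Bx+a\tp x|\le2$. Put
$Z=\max(|y\tp Bx|,|a\tp y|)$. We claim that $\bP(Z\le r)\le2r$. If $\|a\|=1$, this holds
because $|a\tp y|^2$ is uniform on $[0,1]$. If $\|B\|=1$, take $B=\Sigma$ and $x=(u,v)$.
Then
\[
 |y\tp Bx|=|\sigma_1u\bar v-\sigma_2\bar uv|\ge|\im(u\bar v)| .
\]
The variable $2\im(u\bar v)$ is a height coordinate on the sphere $\bCP^1$, hence uniform
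on $[-1,1]$. This proves the claim.

Now multiply $x$ by an independent uniform phase, which changes neither $Z$ nor the law of
$(x,y)$. Then $|y\tp Bx+a\tp y|\ge Z|\sin\vartheta|$, with $\vartheta$ uniform and
independent of $Z$. The probability in the lemma is therefore at most $2r+2/(tr)$. Take
$r=t^{-1/2}$.
\end{proof}

\section{The Ginibre case: the circular law}\label{sec:gin}

\begin{proof}[Proof of Theorem~\ref{th:key}]
Let $M=G+\diag(z_1,\dots,z_{n-1},0)$, and let $C$ be the cofactor vector of its last
column. Given the other columns, $\per M$ is a centered complex Gaussian of variance
$\|C\|^2/n$. Hence $F(\zeta_1,\dots,\zeta_{n-1},0)$ differs from $\bE\log\|C\|^2$ by a
constant.

Fix $j<n$ and condition on all columns except the $j$th and the last. Write the $j$th
column of $G$ as $x/\sqrt n$. By \eqref{eq:cof}, with $B=B_0/\sqrt n$ and $a=B_0e_j$,
\[
 C=Bx+z_ja,\qquad a\tp x=\sqrt n\,C_j .
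\]
Lemma~\ref{lem:gauss}, averaged over the conditioning, gives
\[
 \frac{\partial^+F}{\partial\log\zeta_j}\le n\zeta_j\,\bE\frac{|C_j|^2}{\|C\|^2}.
\]
One-sided directional derivatives of a convex function are subadditive in the direction.
At $\zeta_1=\dots=\zeta_{n-1}=\zeta$ we thus obtain
\[
 \frac{d^+f^0}{d\log\zeta}\le n\zeta\sum_{j<n}\bE\frac{|C_j|^2}{\|C\|^2}\le n\zeta .
\]
By \eqref{eq:master}, this is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:gin}]
Let $\gamma$ be Euler's constant. By \eqref{eq:trivial},
$f^0(1)\ge\bE\log|G_{nn}|^2=-\log n-\gamma$. Integrating the bound just proved, we find
for $0\le\zeta\le1$
\[
 f(\zeta)\ge f^0(\zeta)\ge f^0(1)-n(1-\zeta)\ge n(\zeta-1)-\log n-\gamma .
\]
For $\zeta\ge1$ we have $f(\zeta)\ge n\log\zeta$. So Proposition~\ref{prop:crit} applies
with $\beta=\log n+\gamma$ and, by Lemma~\ref{lem:second}, with $e^\alpha=e\sqrt n$. The
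resulting $\varepsilon$ is at most $2\log n+\gamma+2\log(1+e)<2\log n+4$.
\end{proof}

\section{The unitary case: the uniform law on a cap}\label{sec:cue}

Let $U$ be Haar distributed in $U(N)$, with columns $u_1,\dots,u_N$, and let $X_m$ be its
$m\times m$ corner. We write $F_m$, $f_m$, $f_m^0$ for the profiles of $X_m$. The cofactor
vector $C$ and the matrices $B_0$ are extended by zeros to size $N$.

\subsection{The density bound}
For a Gaussian probe column, the variance of the permanent is proportional to $\|C\|^2$. A
unitary probe column sees only the part of $C$ which is not spent on the other columns.
Lemma~\ref{lem:sphere} bounds the part that is lost.

\begin{proposition}\label{prop:cue}
Let $2\le m\le N-2$ and $d=N-m+2$. For $0<\zeta\le\zeta_*\le1$,
\[
 f_m^0(\zeta_*)-f_m^0(\zeta)\le(N+m)\log\frac{1+\zeta_*}{1+\zeta}
 +\frac{Km}{\sqrt d}\Bigl(1+\log\frac{\zeta_*}\zeta\Bigr).
\]
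\end{proposition}

\begin{proof}
\emph{Step 1: random radii.}
Let $\rho_1,\dots,\rho_{m-1}$ be independent of each other and of $U$, each distributed as
the length of a standard complex Gaussian vector in $\bC^d$. Put
\[
 z_j=\sqrt{d\,\zeta_j}\big/\rho_j,\qquad M=X_m+\diag(z_1,\dots,z_{m-1},0).
\]
Let $C$ be the cofactor vector of the last column of $M$, and define
\begin{equation}\label{eq:parseval}
 h_j=C\tp u_j,\qquad S=\|C\|^2-\sum_{j<m}|h_j|^2,\qquad
 \Phi(\zeta_1,\dots,\zeta_{m-1})=\bE\log S .
\end{equation}
Given $u_1,\dots,u_{m-1}$, the column $u_m$ is uniform on the unit sphere of their
orthogonal complement. The squared norm of $u\mapsto C\tp u$ on this complement is $S$, and
$\per M=C\tp u_m$. So $\Phi=\bE\log|\per M|^2+c_d$, where $c_d$ depends only on $d$.

Thus $\Phi-c_d$ is the convolution of $F_m(\,\cdot\,,0)$ with a probability density in the
variables $\log\zeta_j$. By Lemma~\ref{lem:profile}, $\Phi$ is convex and $C^1$ in these
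variables, with partial derivatives in $[0,1]$. Since
$\bE|\log(\rho_j^2/d)|\le K/\sqrt d$, we also have
\begin{equation}\label{eq:radii}
 \bigl|\Phi(\zeta,\dots,\zeta)-c_d-f_m^0(\zeta)\bigr|\le Km/\sqrt d .
\end{equation}

At a diagonal point $(\zeta,\dots,\zeta)$ with $\zeta\le1$, put
\[
 \mu=\frac{\partial\Phi}{\partial\log\zeta_j},\qquad
 \kappa=d\,\bE\frac{|C_j|^2}S,\qquad \ell=d\,\bE\frac{|h_j|^2}S .
\]
These numbers do not depend on $j<m$, because rows and columns can be permuted
simultaneously. We derive three inequalities between them.

\smallskip\noindent\emph{Step 2: the sum rule.}
Divide the definition of $S$ in \eqref{eq:parseval} by $S$, and use
$\sum_{j<m}|C_j|^2\le\|C\|^2$. This gives
\begin{equation}\label{eq:first}
 \kappa\le\frac d{m-1}+\ell .
\end{equation}

\smallskip\noindent\emph{Step 3: the spherical inequality.}
Condition on $u_l$ and $\rho_l$ for $2\le l\le m-1$. Let $A:\bC^d\to\bC^N$ be an isometry
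onto the orthogonal complement of these $m-2$ columns. Then $u_1=A\xi$ with $\xi$ uniform
on the unit sphere. Take $B_0$ for $j=1$, and put $B=A\tp B_0A$ and $a=A\tp B_0e_1$. The
matrix $B$ is symmetric, and \eqref{eq:cof} yields
\[
 b:=A\tp C=B\xi+z_1a,\qquad h_1=\xi\tp b,\qquad S=\|b\|^2-|h_1|^2,\qquad C_1=a\tp\xi .
\]
This is the situation of \eqref{eq:bhS}. Apply Lemma~\ref{lem:sphere} for each value of
$\rho_1$, and average over $\rho_1$ and the conditioning. The left derivatives average to
$\mu$, because $\Phi$ is $C^1$. We obtain
\begin{equation}\label{eq:second}
 \ell\le\frac d{d-2}\Bigl(2-\mu+\frac2{d-3}\Bigr)\le2-\mu+\frac Kd .
\end{equation}
In particular, at the diagonal point,
\begin{equation}\label{eq:close}
 \bE\log\|b\|^2-\bE\log S\le\bE\frac{|h_1|^2}S\le\frac Kd .
\end{equation}

\smallskip\noindent\emph{Step 4: the Gaussian inequality.}
The vector $x=\rho_1\xi$ is standard Gaussian, and $\rho_1b=Bx+\sqrt{\zeta_1}\sqrt d\,a$.
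Let $L(\zeta_1)=\bE\log\|b\|^2$, with the other variables kept equal to $\zeta$. For
$\tau>0$, Lemma~\ref{lem:gauss} applied to $B$ and $\sqrt d\,a$ gives
\[
 L((1+\tau)\zeta)-L(\zeta)\le\tau\zeta\,d\,\bE\frac{|a\tp\xi|^2}{\|b\|^2}\le\tau\zeta\kappa .
\]
By convexity of $\Phi$, the inequality $S\le\|b\|^2$ and \eqref{eq:close},
\[
 \mu\log(1+\tau)\le\Phi((1+\tau)\zeta,\zeta,\dots,\zeta)-\Phi(\zeta,\dots,\zeta)
 \le\tau\zeta\kappa+\frac Kd .
\]
Take $\tau=d^{-1/2}$. Since $0\le\mu\le1$ and $\log(1+\tau)\ge\tau-\tau^2/2$, it follows
that
\begin{equation}\label{eq:third}
 \mu\le\zeta\kappa+K/\sqrt d .
\end{equation}

\smallskip\noindent\emph{Step 5: conclusion.}
Combine \eqref{eq:first}, \eqref{eq:second} and \eqref{eq:third}, and note that
$d+2(m-1)=N+m$. The result is
\[
 (m-1)\mu\le(N+m)\frac\zeta{1+\zeta}+\frac{Km}{\sqrt d}.
\]
The left side is the derivative of $\Phi(\zeta,\dots,\zeta)$ with respect to $\log\zeta$.
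Integrate it from $\zeta$ to $\zeta_*$ and use \eqref{eq:radii}.
\end{proof}

\begin{remark}
The ratio $\zeta/(1+\zeta)$ is the Fubini--Study mass of the disc $|z|^2\le\zeta$. Its
denominator comes from the term $-\mu$ in Lemma~\ref{lem:sphere}. This term is what turns
the flat law of the Ginibre case into a spherical one.
\end{remark}

\subsection{Removing columns and small shifts}
Proposition~\ref{prop:cue} loses its force when $m$ is too close to $N$ or $\zeta$ is too
close to $0$. The next lemma bridges both gaps.

\begin{lemma}\label{lem:crude}
For $2\le m\le N$ and $\zeta\ge0$,
\[
 f_m(\zeta)\ge f_{m-1}(\zeta)-5\log N-10,\qquad f_m(0)\ge f_m(N^{-9})-16 .
\]
\end{lemma}

\begin{proof}
Let $M=X_m+\diag(z_1,\dots,z_{m-1},0)$ with arbitrary fixed $z_j$. Let $C$ be the cofactor
vector of the last column and $P=\per M=C\tp u_m$. Fix $l\ne m$ in $\{1,\dots,N\}$ and
condition on all columns of $U$ except $u_l$ and $u_m$. These two form a Haar basis of a
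fixed plane.

If $l<m$, then $C=B_0(u_l+z_le_l)$. If $l>m$, then $C$ is constant. In both cases
Lemma~\ref{lem:U2} gives $\bP(|C\tp u_l|>t|P|)\le4t^{-1/2}$. Since
$|C_m|^2\le\|C\|^2=\sum_{l\le N}|C\tp u_l|^2$, a union bound yields
\[
 \bP(|C_m|>t|P|)\le4N^{5/4}t^{-1/2}
\]
for $t>\sqrt N$; for smaller $t$ the bound is trivial. Hence, for $s>0$,
\[
 \bE\log^+\frac{s|C_m|^2}{|P|^2}
 \le\int_1^\infty\min\bigl(1,\,4N^{5/4}(s/t)^{1/4}\bigr)\frac{dt}t .
\]

For $s=1$ the integral is at most $5\log N+10$. When all $|z_j|^2$ equal $\zeta$ we have
$\bE\log|C_m|^2=f_{m-1}(\zeta)$ and $\bE\log|P|^2=f_m^0(\zeta)\le f_m(\zeta)$. This proves
the first claim.

For $s=N^{-9}$ the integral is at most $16/N$. By \eqref{eq:max} and symmetry, raising any
one $\zeta_j$ from $0$ to $N^{-9}$ increases $F_m$ by at most $16/N$, whatever the other
variables are. Raising them one after another proves the second claim.
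\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cue}]
Put $\zeta_*=n/N$, and write $V(\zeta)$ for the potential \eqref{eq:Vtheta} with
$\theta=N/n$. We claim that
\begin{equation}\label{eq:goal}
 f_n(\zeta)\ge nV(\zeta)-Kn^{2/3}\log N\qquad\text{for all }\zeta\ge0 .
\end{equation}
For $\zeta\ge\zeta_*$ this follows from \eqref{eq:trivial}.

Let $N^{-9}\le\zeta\le\zeta_*$ and take $m=n-\lceil n^{2/3}\rceil$. Then $2\le m\le N-2$
and $m/\sqrt d\le n^{2/3}$. By Lemma~\ref{lem:crude}, \eqref{eq:trivial} and
Proposition~\ref{prop:cue},
\[
 f_n(\zeta)\ge f_m^0(\zeta)-Kn^{2/3}\log N
 \ge f_m^0(\zeta_*)-(N+n)\log\frac{1+\zeta_*}{1+\zeta}-Kn^{2/3}\log N .
\]
Also $\bE\log|U_{mm}|^2=-\sum_{k<N}1/k$ and $\zeta_*\le1$, so \eqref{eq:trivial} gives
$f_m^0(\zeta_*)\ge n\log\zeta_*-\log N-1$. This proves \eqref{eq:goal} in the present
range.

For $\zeta<N^{-9}$ we have $f_n(\zeta)\ge f_n(0)\ge f_n(N^{-9})-16$ and
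$V(\zeta)\le V(N^{-9})$. So \eqref{eq:goal} holds here too.

The theorem now follows from \eqref{eq:goal}, Lemma~\ref{lem:second} and
Proposition~\ref{prop:crit}, since $\nu_\theta$ depends continuously on $\theta$.
\end{proof}

\section{The Hermitian case: the semicircle law}\label{sec:wig}

Here the limiting potential is harmonic off a segment, and the one-sided bound is enough.
We may assume that $Q$ is a positive integer. Define monic polynomials $q_m$ by
\[
 q_0=1,\qquad q_1=z,\qquad q_{m+1}=zq_m+\frac mn\,q_{m-1}.
\]
Then $q_m$ is the sum over all matchings of $m$ points, with weight $1/n$ for each pair and
$z$ for each unmatched point. The polynomials
$\pi_m(w)=i^{-m}q_m(iw)\sqrt{n^m/m!}$ are the orthonormal Hermite polynomials for the normal
law of variance $1/n$. It is classical that the zeros of $\pi_n$ lie in $[-2,2]$ and that
their distribution tends to the semicircle law.

\begin{lemma}\label{lem:wig}
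If $\re z\ne0$, then
$\bE|p_H(z)|^2\le(n+1)^{2Q}\bigl(1+|\re z|^{-2}\bigr)|q_n(z)|^2$.
\end{lemma}

\begin{proof}
In the expansion of $p_H$, a fixed point contributes $z+H_{ii}$ and a transposition
contributes $\frac1n+(|H_{ij}|^2-\frac1n)$. Multiplying out, we get
\[
 p_H(z)=\sum_{J\subset\{1,\dots,n\}}q_{n-|J|}(z)\sum_{\omega\in\operatorname{Sym}(J)}Y_\omega .
\]
Here $Y_\omega$ is a product over the cycles of $\omega$. The factor is $H_{ii}$ for a fixed
point, $|H_{ij}|^2-\frac1n$ for a transposition, and the product of the entries along the
cycle otherwise.

Thus $Y_\omega$ is a product of independent centered variables, one for each edge or loop of
the undirected graph of $\omega$. Terms with different graphs are orthogonal. At most
$2^{\cyc\omega}$ permutations have the same graph as $\omega$, and
$\bE|Y_\omega|^2\le Q^{\cyc\omega}n^{-|J|}$. For $s\le n$ we have
$\sum_{\omega\in S_s}(2Q)^{\cyc\omega}=s!\binom{2Q+s-1}{s}\le s!\,(n+1)^{2Q}$. With $z=iw$
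this gives
\[
 \bE|p_H(z)|^2\le(n+1)^{2Q}\sum_{s=0}^n\binom ns\frac{s!}{n^s}|q_{n-s}(z)|^2
 =(n+1)^{2Q}\,\frac{n!}{n^n}\sum_{m=0}^n|\pi_m(w)|^2 .
\]
Let $\Pi=\sum_{m<n}|\pi_m(w)|^2$. By the Christoffel--Darboux formula,
\[
 |\im w|\,\Pi=\bigl|\im\bigl(\pi_n(w)\overline{\pi_{n-1}(w)}\bigr)\bigr|\le|\pi_n(w)|\sqrt\Pi .
\]
So $\Pi\le|\pi_n(w)|^2/|\im w|^2$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:wig}]
Parametrize the complement of $[-2i,2i]$ by $z(v)=i(v+1/v)$, $|v|>1$. For a monic polynomial
$p$ of degree $n$, the function $v^{-n}p(z(v))$ is holomorphic there and has modulus one at
infinity. So the mean of $\log|p(z(v))|$ over the circle $|v|=r>1$ is at least $n\log r$.
Equality holds for $p=q_n$, whose zeros lie on the segment.

Hence $Y=\log|p_H/q_n|^2$ has a nonnegative mean over each such circle. Since $|Y|=2Y^+-Y$
and $|\re z(re^{i\vartheta})|=(r-1/r)|\sin\vartheta|$, Lemma~\ref{lem:wig} gives
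\[
 \bE\int_0^{2\pi}|Y|\,\frac{d\vartheta}{2\pi}
 \le2\int_0^{2\pi}\log\bigl(1+\bE e^{Y}\bigr)\frac{d\vartheta}{2\pi}
 \le4Q\log(n+1)+K+K\bigl|\log(r-1/r)\bigr| .
\]
Integrate over $r$ and use $|z'(v)|\le2$. We see that $\bE\int|Y|\,dx\,dy=O(\log n)$ over
every compact subset of $\bC$. For $\varphi\in C_c^2(\bC)$, the integrals of $\varphi$
against $\mu_H$ and against the empirical zero measure of $q_n$ differ by
$\frac1{4\pi n}\int Y\Delta\varphi\,dx\,dy$. This is $O(\log n/n)$ in $L^1$, and the theorem
follows.
\end{proof}

\section{Open problems}\label{sec:open}

\begin{enumerate}
\item Find the limit of $\mu_X$ for $X=(A+\lambda B)/\sqrt{1+|\lambda|^2}$, with $A,B$
independent GUE matrices. Theorem~\ref{th:gin} covers $\lambda=\pm i$ and
Theorem~\ref{th:wig} covers real $\lambda$. They suggest the elliptic law of the
eigenvalues, rotated by a right angle.

\item Prove the circular law for the permanental roots of real Gaussian matrices, and of
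matrices with general i.i.d.\ entries. The second moment is the same, but
Lemma~\ref{lem:gauss} is no longer available.

\item Can the error $n^{2/3}\log N$ in Theorem~\ref{th:cue} be replaced by $\log N$?

\item Find the analogue of the single ring theorem for the permanental roots of
bi-unitarily invariant ensembles.

\item Describe the roots of $p_G$ on the scale $n^{-1/2}$. Do they behave like Ginibre
eigenvalues, or like the zeros of the planar Gaussian analytic function?
\end{enumerate}

\begin{thebibliography}{KL2}

\bibitem[AA]{AA} Aaronson, S., Arkhipov, A., The computational complexity of linear
optics, \emph{Theory Comput.} \textbf{9} (2013), 143--252.

\bibitem[EM]{EM} Eldar, L., Mehraban, S., Approximating the permanent of a random matrix
with vanishing mean, in \emph{Proc. 59th IEEE Symposium on Foundations of Computer
Science}, 2018, 23--34.

\bibitem[Fy]{Fy} Fyodorov, Y.~V., On permanental polynomials of certain random matrices,
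\emph{Int. Math. Res. Not.} \textbf{2006}, Art. ID 61570.

\bibitem[HJ]{HJ} Horn, R.~A., Johnson, C.~R., \emph{Matrix Analysis}, second edition.
Cambridge University Press, Cambridge, 2013.

\bibitem[KL1]{KL1} Koehler, F., Leung, P.~K., Approximating the permanent of a random
matrix with polynomially small mean: zeros and universality, arXiv:2604.01367 (2026).

\bibitem[KL2]{KL2} Koehler, F., Leung, P.~K., Anticoncentration of the permanent in
Ginibre ensembles, preprint (2026).

\bibitem[Sh]{Sh} Shapiro, B., Level crossings in random matrices III: analogues of Girko's
circular law and Wigner's semicircle law, arXiv:2604.25785 (2026).

\bibitem[TV]{TV} Tao, T., Vu, V., On the permanent of random Bernoulli matrices,
\emph{Adv. Math.} \textbf{220} (2009), 657--669.

\end{thebibliography}
\end{document}
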